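\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\gf}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\fr}[1]{\langle #1\rangle}

\title{Helleseth's Vanishing Conjecture Is False in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
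\maketitle

\begin{abstract}
In 1971, Helleseth conjectured that the cross-correlation between a $p$-ary
$m$-sequence of period $p^n-1>1$ and its $d$-decimation takes the value $-1$
whenever $\gcd(d,p^n-1)=1$ and $d\equiv1\pmod{p-1}$. We disprove this
conjecture. For every prime $p$, including $p=2$, it fails for a set of
degrees $n$ of natural density one. It also fails for some decimations
$d=s(p^m-1)+1$ when $n/m$ is a suitable constant, although it holds for
Niho decimations, where $n/m=2$.

The proof is $p$-adic. We prescribe $d$ on a subfield and choose it at random
otherwise. An entropy count shows that, with high probability, one Frobenius
orbit of characters then dominates the Gauss sum expansion of the correlation
function. This orbit contributes a multiple of a Gauss period, which is never
zero.
\end{abstract}

\section{Introduction and main results}\label{sec:intro}

Let $p$ be a prime, let $q=p^n$, and let $\{s(t)\}$ be a $p$-ary $m$-sequence
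of period $q-1$. Up to a shift, every $m$-sequence of this period is a
decimation $\{s(dt)\}$ with $\gcd(d,q-1)=1$. With $\zeta_p=\exp(2\pi i/p)$,
the two sequences have cross-correlation
\[
 C_d(\tau)=\sum_{t=0}^{q-2}\zeta_p^{\,s(t+\tau)-s(dt)},
 \qquad 0\le\tau\le q-2.
\]
These numbers are all rational integers exactly when $d\equiv1\pmod{p-1}$
\cite[Theorem~4.2]{H76}. We call $d$ \emph{admissible} if it satisfies this
congruence and is coprime to $q-1$. For $p=2$, only the coprimality is
required.

The distribution of $C_d(\tau)$ is known only for special families of
decimations; see the surveys \cite{HL24,K18}. Many of them have the form
$d=s(p^m-1)+1$ with $n=2m$, introduced for $p=2$ by Niho~\cite{N72}. A recent
example is the binary case $s=4$, settled by Xiong and Yan~\cite{XY26} after
work of Helleseth, Katz, and Li~\cite{HKL21}. In all the admissible families,
$-1$ is one of the correlation values. Helleseth predicted in 1971 that this
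is a general law.

\begin{conj}[{Helleseth \cite[Conjecture~5.1]{H76}}]\label{conj}
If $q>2$ and $d$ is admissible, then $C_d(\tau)=-1$ for some $\tau$.
\end{conj}

This is known as the vanishing conjecture, or the $-1$ conjecture. It is
Conjecture~11.1 in~\cite{K18} and Open Problem~4 in~\cite{HL24}. For $d=q-2$,
it was proved by means of elliptic curves by Lachaud and
Wolfmann~\cite{LW90} for $p=2$ and by N.~Katz and Livn\'e~\cite{KL89} for
$p=3$. For Niho decimations, it was proved by Charpin~\cite{C04} for $p=2$ and
by Helleseth, Lahtonen, and Rosendahl~\cite{HLR07} in general; see
also~\cite{Ng20}. D.~Katz~\cite{K12} proved it for decimations with three
correlation values. For an arbitrary admissible $d$, Aubry and
Langevin~\cite{AL13} showed that $C_d(\tau)\equiv-1\pmod3$ for some $\tau$.
Langevin verified the conjecture by computer for $p=2$ and $n\le25$;
see~\cite{KL16}.

We show that Conjecture~\ref{conj} is false for every $p$. Write $v_p$ for the
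$p$-adic valuation, with $v_p(0)=\infty$, and put
\begin{equation}\label{eq:e}
 (e,\kappa)=
 \begin{cases}
 (1,\ 2),&p=2,\\
 (1+p+\cdots+p^{p-3},\ 1),&p\text{ odd}.
 \end{cases}
\end{equation}

\begin{theorem}\label{thm:main}
Let $p$ be a prime, and let $k\ge1200p^2$ be a power of a prime $\ell\ge p$.
Let $n=kr$, where $r\ge p^k$ is an integer. The set
\[
 \cD_n=\{d:1\le d<p^n-1,\ \gcd(d,p^n-1)=1,\ d\equiv-e\ (\mathrm{mod}\ p^k-1)\}
\]
is nonempty and consists of admissible decimations. For all $d\in\cD_n$, apart
from a proportion less than $10^{-6}$, we have
\[
 \kappa r\le v_p\bigl(C_d(\tau)+1\bigr)<(\kappa+1)r
 \qquad\text{for every }\tau.
\]
In particular, for these $d$ the value $-1$ does not occur.
\end{theorem}

For these decimations, the correlation values avoid a whole interval around
$-1$, since $|C_d(\tau)+1|\ge q^{\kappa/k}$. If $k$ is fixed and $r$ grows,
the counterexamples form a proportion of all admissible decimations that is
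bounded away from zero. Varying $k$ gives the following.

\begin{corollary}\label{cor:density}
For every prime $p$, the set of $n$ for which Conjecture~\ref{conj} fails over
$\gf_{p^n}$ has natural density one. For $p=2$, this set contains all
sufficiently large powers of $2$.
\end{corollary}

The case $p=2$ also refutes Leander's proposed extension of the conjecture to
arbitrary permutations \cite[Conjecture~3]{AL13}.

A Niho decimation is linear on a subfield of index two. One might hope that
the conjecture survives whenever $x^d$ is linear on a subfield of fixed index
and $q$ is large. This is also false.

\begin{theorem}\label{thm:niho}
Let $p$ and $k$ be as in Theorem~\ref{thm:main}, and put $h=kp^k$. Let $m>p^h$
be a prime and $n=hm$. There is an admissible decimation of the form
$d=s(p^m-1)+1$ such that $C_d(\tau)\ne-1$ for every $\tau$.
\end{theorem}

The constants above are chosen for short proofs. A more careful count gives
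the following binary example.

\begin{theorem}\label{thm:example}
Let $p=2$ and $n=19\cdot1000003$. Among the units $d$ modulo $2^n-1$ with
$d\equiv-1\pmod{2^{19}-1}$, more than $90\%$ satisfy $C_d(\tau)\ne-1$ for
every $\tau$.
\end{theorem}

Here is the idea of the proof. The number $C_d(\tau)+1$ is a sum, over
multiplicative characters, of products of two Gauss sums, and Stickelberger's
theorem gives the valuation of each product. Aubry, Katz, and
Langevin~\cite[Section~4]{AKL15} used the characters coming from a subfield to
bound the \emph{smallest} valuation of $C_d(\tau)+1$. To exclude the value
$-1$, we have to bound the \emph{largest} valuation.

The congruence $d\equiv-e\pmod{p^k-1}$ produces one Frobenius orbit of
subfield characters whose terms have valuation $\kappa n/k$. The main point is
that, for most $d$ in this class, every character that does not come from
$\gf_{p^k}$ gives a term of valuation greater than $\varepsilon n$, where
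$\varepsilon>0$ does not depend on $k$. For large $k$, the distinguished orbit
is therefore separated from all other terms by a gap that grows with $n$. Its
contribution is a constant times a Gauss period. Only finitely many periods
occur, independently of $n$, and none is zero. Once the gap exceeds their
valuations, the other terms cannot cancel this contribution.

The random choice of $d$ is an arithmetic analogue of the Gilbert--Varshamov
argument for double circulant codes \cite{CPW69,K74}. The entropy estimate is
modelled on the bound for low-weight words in group codes used by Bazzi and
Mitter~\cite{BM06}.

Section~\ref{sec:pre} fixes the notation. Section~\ref{sec:criterion} proves a
criterion for the absence of the value $-1$. Section~\ref{sec:count} contains
the entropy count, which is applied in Section~\ref{sec:main} to prove
Theorem~\ref{thm:main} and in Section~\ref{sec:niho} to prove
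Theorem~\ref{thm:niho}. The Gauss periods are treated in
Appendix~\ref{app:period}, and Theorem~\ref{thm:example} in
Appendix~\ref{app:example}.

\section{Preliminaries}\label{sec:pre}

\subsection{Digit averages}

Let $\T$ be the group of elements of $\Q/\Z$ of order prime to $p$. For
$p\nmid M$, let $\T[M]=\{x\in\T:Mx=0\}$, a cyclic group of order $M$. For
$x\in\T$, let $\fr x\in[0,1)$ be its fractional part and $\|x\|$ its distance
to the nearest integer. If $x\in\T[p^n-1]$, put
\[
 \mu(x)=\frac1n\sum_{i=0}^{n-1}\fr{p^ix},\qquad
 \nu(x)=\frac1n\sum_{i=0}^{n-1}\|p^ix\|.
\]
Both are averages over the orbit of $x$ under multiplication by $p$, so they
do not depend on the choice of $n$. We have
\begin{equation}\label{eq:nu}
 \nu(x)\le\mu(x),\qquad \nu(px)=\nu(-x)=\nu(x),\qquad
 \nu(x+y)\le\nu(x)+\nu(y).
\end{equation}
In particular,
\begin{equation}\label{eq:difference}
 \nu\bigl((p^i-1)x\bigr)\le2\nu(x)\qquad(i\ge1).
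\end{equation}
Let $\wt(j)$ be the sum of the base-$p$ digits of $j$. Summing the cyclic
shifts of these digits gives
\begin{equation}\label{eq:wt}
 n\,\mu\Bigl(\frac j{p^n-1}\Bigr)=\frac{\wt(j)}{p-1},\qquad 0\le j<p^n-1.
\end{equation}

\begin{lemma}\label{lem:escape}
Let $L$ be a positive integer, and let $z\in\T$ be nonzero of order at most
$p^L$. Then $\|p^iz\|>1/(2p)$ for some $0\le i<L$. Consequently,
$\nu(z)>1/(2pL)$.
\end{lemma}

\begin{proof}
If $\|y\|\le1/(2p)$, then $\|py\|=p\|y\|$. If the first assertion failed, we
would therefore have $\|p^Lz\|=p^L\|z\|\ge1$, which is impossible. Applying
the first assertion to $p^jz$ gives $\sum_{i=0}^{L-1}\|p^{i+j}z\|>1/(2p)$ for
every $j$. Averaging over $j$ proves the second.
\end{proof}

\subsection{Gauss sums}

Let $\psi(u)=\zeta_p^{\tr(u)}$, where $\tr$ is the trace from $\gf_q$ to
$\gf_p$. For $\gcd(d,q-1)=1$, put
\[
 W_d(a)=\sum_{u\in\gf_q}\psi(u^d-au),\qquad a\in\gf_q.
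\]
Shifting the sequence only permutes the correlation values, so we may assume
that $s(t)=\tr(\xi^t)$ for a primitive element $\xi$. The substitution
$u=-\xi^t$ then gives
\begin{equation}\label{eq:CW}
 C_d(\tau)+1=W_d(\xi^\tau).
\end{equation}

Fix an extension $v$ of $v_p$ to the algebraic numbers. Identify $\gf_q$ with
the residue field of $\Z[\exp(2\pi i/(q-1))]$ at $v$, and let $\omega$ be the
Teichm\"uller character of $\gf_q^*$. For $x=j/(q-1)\in\T[q-1]$, define
\[
 \chi_x=\omega^j,\qquad G(x)=\sum_{u\in\gf_q^*}\chi_x(u)^{-1}\psi(u).
\]
Then $G(0)=-1$ and $G(px)=G(x)$. By \eqref{eq:wt}, Stickelberger's theorem
takes the following form.

\begin{lemma}[{\cite[Chapter~1, Theorem~2.1]{L90}}]\label{lem:stick}
For $x\in\T[q-1]$, we have $v(G(x))=n\mu(x)$.
\end{lemma}

The next expansion is standard \cite[Section~4]{AKL15}. Put
\[
 \lambda_d(x)=\mu(x)+\mu(-dx).
\]
Note that $\lambda_d(x)\ge\nu(x)+\nu(dx)$ by \eqref{eq:nu}.

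\begin{lemma}\label{lem:expansion}
For $a\in\gf_q^*$,
\begin{equation}\label{eq:expansion}
 (q-1)W_d(a)=q+\sum_{0\ne x\in\T[q-1]}G(x)G(-dx)\chi_{-dx}(-a).
\end{equation}
The term indexed by $x$ has valuation $n\lambda_d(x)$.
\end{lemma}

\begin{proof}
For $u\ne0$, Fourier inversion gives $\psi(u)=(q-1)^{-1}\sum_xG(x)\chi_x(u)$.
Hence
\[
 W_d(a)-1=\frac1{(q-1)^2}\sum_{x,y\in\T[q-1]}G(x)G(y)\chi_y(-a)
 \sum_{u\in\gf_q^*}\chi_{dx+y}(u).
\]
The inner sum is $q-1$ if $y=-dx$, and zero otherwise. Separating the term
$x=0$ gives \eqref{eq:expansion}. The valuations follow from
Lemma~\ref{lem:stick}.
\end{proof}

\subsection{Entropy and Euler's function}

For a random variable $Y$ with finitely many values, let $H(Y)$ be its Shannon
entropy, taken with natural logarithms. Suppose that an element of a nonempty
finite set $S$ is determined by the values of functions $Y_1,\dots,Y_t$ on
$S$. With the uniform distribution on $S$, subadditivity of entropy gives
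\begin{equation}\label{eq:subadditive}
 \ln|S|\le H(Y_1)+\cdots+H(Y_t).
\end{equation}
If $Y$ is integer valued, Gibbs' inequality, applied with the distribution on
$\Z$ proportional to $256^{-|j|}$, gives
\begin{equation}\label{eq:gibbs}
 H(Y)\le\ln\frac{257}{255}+\E|Y|\cdot\ln256.
\end{equation}
We also use two elementary bounds for Euler's function:
\begin{equation}\label{eq:phi}
 \varphi(N)\ge\sqrt{N/2},\qquad \varphi(MN)\ge\varphi(M)\varphi(N).
\end{equation}

\section{Subfield characters and a nonvanishing criterion}
\label{sec:criterion}

From now on, $k>p$ is a power of a prime that is at least $p$. In particular,
$k\ge3$. With $e$ and $\kappa$ as in \eqref{eq:e}, put
\[
 A=p^k-1,\qquad \cO=\{p^i/A:0\le i<k\}\subset\T[A],\qquad
 c=\frac Ak\log_pk.
\]
Note that $c<p^k$. For every multiple $n$ of $k$, define $\cD_n$ as in
Theorem~\ref{thm:main}. The characters $\chi_x$ with $x\in\T[A]$ are those
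that factor through the norm from $\gf_q$ to $\gf_{p^k}$.

\begin{lemma}\label{lem:gcd}
We have $\gcd(k,A)=\gcd(e,A)=1$ and $-e\equiv1\pmod{p-1}$. Hence $\cD_n$ is
nonempty and consists of admissible decimations.
\end{lemma}

\begin{proof}
Let $\ell\ge p$ be the prime dividing $k$. By Fermat's little theorem,
$A\equiv p-1\not\equiv0\pmod\ell$, so $\gcd(k,A)=1$. The assertions about $e$
are trivial for $p=2$. For odd $p$, we have $e\equiv p-2\equiv-1\pmod{p-1}$.
Also $e$ divides $p^{p-2}-1$ and $\gcd(k,p-2)=1$. Thus $\gcd(e,A)$ divides
$p-1$, and so equals $1$. The last assertion follows because $p-1$ divides $A$
and every unit modulo $A$ lifts to a unit modulo $p^n-1$.
\end{proof}

For $d\in\cD_n$ and $x\in\T[A]$, we have $-dx=ex$. The next lemma identifies
the subfield terms of least valuation in \eqref{eq:expansion}.

\begin{lemma}\label{lem:subfield}
Let $x\in\T[A]$ be nonzero. Then $k(\mu(x)+\mu(ex))$ equals $\kappa$ if
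$x\in\cO$, and is at least $\kappa+1$ otherwise.
\end{lemma}

\begin{proof}
Write $x=j/A$ and $ex=j'/A$ with $0<j,j'<A$. By \eqref{eq:wt}, the quantity in
question is
\[
 \sigma=\frac{\wt(j)+\wt(j')}{p-1}.
\]
Moreover, $x\in\cO$ if and only if $\wt(j)=1$. For $p=2$, we have
$\sigma=2\wt(j)$, and the lemma follows.

Let $p$ be odd. Since $\wt(j)+\wt(j')\equiv(1+e)j\equiv0\pmod{p-1}$, the
number $\sigma$ is an integer. If $\wt(j)\ge p-1$, then $\sigma>1$, so
$\sigma\ge2$. Suppose that $\wt(j)\le p-2$. Modulo $A$, the number $ej$ is the
sum of the cyclic shifts of the $k$ digits of $j$ by $0,1,\dots,p-3$ places.
Since $k>p$, the digits added in any one position come from distinct positions
of $j$, so their sum is at most $p-2$. There are no carries, and the result is
less than $A$. Hence $\wt(j')=(p-2)\wt(j)$ and $\sigma=\wt(j)$.
\end{proof}

For a complex number $\zeta$ with $\zeta^A=1$, define the Gauss period
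\[
 \eta(\zeta)=\zeta+\zeta^p+\cdots+\zeta^{p^{k-1}}.
\]
The following lemma is proved in Appendix~\ref{app:period}.

\begin{lemma}\label{lem:period}
If $\zeta^A=1$, then $\eta(\zeta)\ne0$ and $0\le v(\eta(\zeta))\le c$.
\end{lemma}

\begin{theorem}\label{thm:criterion}
Let $n$ be a multiple of $k$ with $n/k>c$, and let $d\in\cD_n$. Suppose that
\begin{equation}\label{eq:hypothesis}
 n\lambda_d(x)>\frac{\kappa n}k+c
 \qquad\text{for all }x\in\T[q-1]\setminus\T[A].
\end{equation}
Then
\[
 \frac{\kappa n}k\le v_p\bigl(C_d(\tau)+1\bigr)\le\frac{\kappa n}k+c
 \qquad\text{for every }\tau.
\]
\end{theorem}

\begin{proof}
Let $a\in\gf_q^*$ and $\zeta=\chi_{e/A}(-a)$, so that $\zeta^A=1$. Since
$G(px)=G(x)$, the terms of \eqref{eq:expansion} with $x\in\cO$ add up to
\[
 G(1/A)\,G(e/A)\,\eta(\zeta).
\]
By Lemmas~\ref{lem:stick}, \ref{lem:subfield}, and~\ref{lem:period}, this
number has valuation $\kappa n/k+v(\eta(\zeta))\le\kappa n/k+c$.

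Every other term on the right of \eqref{eq:expansion} has valuation greater
than $\kappa n/k+c$. For $x\notin\T[A]$, this is \eqref{eq:hypothesis}. For
nonzero $x\in\T[A]\setminus\cO$, Lemma~\ref{lem:subfield} gives valuation at
least $(\kappa+1)n/k$, and $n/k>c$. The term $q$ has valuation
$n\ge(\kappa+1)n/k$, because $k\ge3$.

Since $v(q-1)=0$, we conclude that
\[
 v(W_d(a))=\frac{\kappa n}k+v(\eta(\zeta)).
\]
The theorem follows from \eqref{eq:CW} and Lemma~\ref{lem:period}.
\end{proof}

It remains to find decimations that satisfy \eqref{eq:hypothesis}.

\section{Counting sparse pairs}\label{sec:count}

Put $\delta=1/(200p)$. We call $(z,w)\in\T^2$ a \emph{sparse pair} if
\[
 z\ne0,\qquad w\in\Z z,\qquad \nu(z)\le\delta,\qquad \nu(w)\le\delta.
\]
Let $\cP$ be the set of sparse pairs, and let $\cP_L$ be the finite subset on
which $\ord(z)\le p^L$. These sets depend on neither $k$ nor $n$. We count the
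pairs of all orders up to $p^L$ together, so that no information on the
divisors of $p^n-1$ will be needed.

\begin{lemma}\label{lem:entropy}
For every positive integer $L$, we have $|\cP_L|\le2^{L/4}$. If $L\le100$,
then $\cP_L$ is empty.
\end{lemma}

\begin{proof}
The second assertion follows from Lemma~\ref{lem:escape}. For the first, we
may assume that $\cP_L$ is nonempty.

For $z\in\T$, let $[z]$ be its representative in $(-1/2,1/2]$. Define its
signed digits by
\[
 b_i(z)=p[p^iz]-[p^{i+1}z]\in\Z,\qquad i\ge0.
\]
For every $t\ge1$, telescoping gives
\[
 [z]=\sum_{i=0}^{t-1}b_i(z)p^{-i-1}+p^{-t}[p^tz].
\]
Thus, if two elements have the same first $t$ digits, their representatives
differ by less than $p^{-t}$. The representatives of two distinct elements of
order at most $p^L$ differ by at least $p^{-2L}$. Those of two distinct
multiples of one such element differ by at least $p^{-L}$. A pair
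$(z,w)\in\cP_L$ is therefore determined by the $3L$ integers
\begin{equation}\label{eq:digits}
 b_0(z),\dots,b_{2L-1}(z),\qquad b_0(w),\dots,b_{L-1}(w).
\end{equation}

Choose $(z,w)$ uniformly from $\cP_L$. The map $(z,w)\mapsto(pz,pw)$ permutes
$\cP_L$. Hence $\E\|p^iz\|$ does not depend on $i$, and so it equals
$\E\,\nu(z)\le\delta$. Since $|b_i(z)|\le p\|p^iz\|+\|p^{i+1}z\|$, we obtain
\[
 \E|b_i(z)|\le(p+1)\delta\le\frac3{400}.
\]
The same bound holds for $b_i(w)$. By \eqref{eq:gibbs}, each of the digits
\eqref{eq:digits} has entropy at most
\[
 \ln\frac{257}{255}+\frac3{400}\ln256<0.05.
\]
Now \eqref{eq:subadditive} gives $\ln|\cP_L|\le0.15L<(L/4)\ln2$.
\end{proof}

\begin{theorem}\label{thm:sum}
We have
\[
 \sum_{(z,w)\in\cP}\frac1{\varphi(\ord(z))}<10^{-6}.
\]
\end{theorem}

\begin{proof}
If $p^{L-1}<\ord(z)\le p^L$, then $\varphi(\ord(z))\ge2^{L/2-1}$ by
\eqref{eq:phi}. By Lemma~\ref{lem:entropy}, the sum is at most
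\[
 \sum_{L\ge101}2^{L/4}\,2^{1-L/2}
 =\frac{2^{-97/4}}{1-2^{-1/4}}<4\cdot10^{-7}.\qedhere
\]
\end{proof}

\section{Separating decimations and the main theorem}\label{sec:main}

Put $\varepsilon=\delta/p=1/(200p^2)$. Let $n$ be a multiple of $k$. We call
$d\in\cD_n$ \emph{separating} if
\begin{equation}\label{eq:separating}
 \nu(x)+\nu(dx)>\varepsilon
 \qquad\text{for all }x\in\T[p^n-1]\setminus\T[A].
\end{equation}

\begin{theorem}\label{thm:separating}
For every multiple $n$ of $k$, the proportion of $d\in\cD_n$ that are not
separating is less than $10^{-6}$.
\end{theorem}

\begin{proof}
For $d\in\cD_n$, define the integer $B_d=(d+e)/A$. Suppose that
\eqref{eq:separating} fails at $x$, and put
\[
 z=Ax\ne0,\qquad w=B_dz=dx+ex.
\]
By \eqref{eq:difference}, $\nu(z)\le2\varepsilon\le\delta$. Since $e$ is a sum
of at most $p-1$ powers of $p$, \eqref{eq:nu} gives
\[
 \nu(w)\le\nu(dx)+(p-1)\nu(x)\le(p-1)\varepsilon\le\delta.
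\]
Thus every $d$ that is not separating satisfies $B_dz=w$ for some sparse pair
$(z,w)$ in which the order of $z$ divides $(q-1)/A$.

Fix such a pair, and put $N=\ord(z)$, so that $AN$ divides $q-1$. The equation
$B_dz=w$ determines $B_d$ modulo $N$, and hence $d$ modulo $AN$. Reduction
from the units modulo $q-1$ to the units modulo $AN$ is a surjective
homomorphism. The elements of $\cD_n$ are therefore equally distributed among
the units modulo $AN$ that are congruent to $-e$ modulo $A$. By
\eqref{eq:phi}, the number of these units is
$\varphi(AN)/\varphi(A)\ge\varphi(N)$. So the proportion of $d\in\cD_n$ with
$B_dz=w$ is at most $1/\varphi(N)$. Summing over the sparse pairs and using
Theorem~\ref{thm:sum} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertion is part of Lemma~\ref{lem:gcd}. By
Theorem~\ref{thm:separating}, it is enough to treat a separating $d$. The
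hypotheses give $\varepsilon k\ge6$ and $r\ge p^k>c$. For
$x\in\T[q-1]\setminus\T[A]$, we obtain
\[
 n\lambda_d(x)\ge n\bigl(\nu(x)+\nu(dx)\bigr)>\varepsilon kr\ge6r>\kappa r+c.
\]
Theorem~\ref{thm:criterion} now gives
$\kappa r\le v_p(C_d(\tau)+1)\le\kappa r+c<(\kappa+1)r$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
Let $S$ be a finite set of primes, each at least $1200p^2$. By
Theorem~\ref{thm:main}, the conjecture fails for every sufficiently large $n$
that is divisible by a member of $S$. The remaining $n$ have upper density at
most $\prod_{\ell\in S}(1-1/\ell)$. This product can be made arbitrarily
small, since the sum of the reciprocals of the primes diverges. For the second
assertion, take $k=2^{13}$.
\end{proof}

\begin{rmk}
For $p=2$, the obstruction can be written as a congruence with a Kloosterman
sum over the subfield $K=\gf_{2^k}$. Let $n=kr$, and for $b\in K^*$ put
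\[
 \operatorname{Kl}_{2r}(b)=
 \sum_{\substack{u_1,\dots,u_{2r}\in K\\u_1\cdots u_{2r}=b}}
 (-1)^{\tr_{K/\gf_2}(u_1+\cdots+u_{2r})}.
\]
By the Hasse--Davenport relation, the terms of \eqref{eq:expansion} with
$0\ne x\in\T[A]$ add up to $A\operatorname{Kl}_{2r}(b)-1$, where $b$ is the
norm of $a$ to $K$. Hence, for separating $d$,
\[
 W_d(a)\equiv1-A\operatorname{Kl}_{2r}(b)\pmod{2^{\lceil n/800\rceil}}.
\]
The $q-1$ correlation values thus occupy at most $2^k-1$ residue classes to a
modulus that grows exponentially with $n$.
\end{rmk}

\section{Decimations that are linear on a large subfield}\label{sec:niho}

In this section we prove Theorem~\ref{thm:niho}. Let $k\ge1200p^2$, put
$r=p^k$ and $h=kr$, let $m>p^h$ be a prime, and put $n=hm$. The decimation
will now be prescribed on two subfields, so we must also control products of
characters coming from them.

\subsection{Choice of the decimation}

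\begin{lemma}\label{lem:factor}
Put $M_1=p^h-1$ and $M_2=(p^m-1)/(p-1)$. Then $p^n-1=M_1M_2M_3$ for an integer
$M_3$, and $M_1,M_2,M_3$ are pairwise coprime.
\end{lemma}

\begin{proof}
We have $\gcd(M_1,p^m-1)=p-1$ and $M_2\equiv m\pmod{p-1}$. Hence
$\gcd(M_1,M_2)=1$, and $M_3$ is an integer. Since
$(p^n-1)/M_1\equiv m\pmod{M_1}$ and $m$ is a prime greater than $M_1$, we also
have $\gcd(M_1,M_3)=1$. Finally, let $\ell$ be a prime factor of $M_2$. Then
$p$ has order $m$ modulo $\ell$, so $\ell>m>h$. The integer $M_3$ divides
$(p^n-1)/(p^m-1)$, which is congruent to $h$ modulo $\ell$. Thus
$\ell\nmid M_3$.
\end{proof}

By Theorem~\ref{thm:separating}, there is a separating $d_1\in\cD_h$. There is
also a unit $d_3$ modulo $M_3$ such that
\begin{equation}\label{eq:d3}
 (z,d_3z)\notin\cP\qquad\text{for all }z\in\T[M_3].
\end{equation}
Indeed, for a given sparse pair $(z,w)$ with $z\in\T[M_3]$, the proportion of
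units satisfying $d_3z=w$ is at most $1/\varphi(\ord(z))$, and
Theorem~\ref{thm:sum} applies. Define $d$ modulo $p^n-1$ by
\begin{equation}\label{eq:crt}
 d\equiv d_1\pmod{M_1},\qquad d\equiv1\pmod{M_2},\qquad
 d\equiv d_3\pmod{M_3}.
\end{equation}
Then $d\in\cD_n$. Since $d\equiv1$ modulo the coprime integers $p-1$ and
$M_2$, it has the form $s(p^m-1)+1$.

\subsection{Products of subfield characters}

\begin{lemma}\label{lem:mixed}
For $y\in\T[A]$ and $t\in\T\setminus\T[A]$, put
\[
 \Phi(y,t)=\sum_{i=0}^{k-1}\bigl(\fr{p^iy+t}+\fr{p^iey-t}\bigr).
\]
Then
\[
 \Phi(y,t)\ge\kappa\qquad\text{and}\qquad
 \Phi(y,t)\ge\frac{k}{p+1}\,\|(p-1)t\|.
\]
\end{lemma}

\begin{proof}
Modulo $1$, the sum equals $(1+e)\frac A{p-1}y$, which is zero because $p-1$
divides $1+e$. All its terms are positive, since $t\notin\T[A]$. Thus
$\Phi(y,t)$ is a positive integer. This proves the first inequality for odd
$p$.

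Let $p=2$, and suppose that $\Phi(y,t)=1$. Then the $i$th summand
$\fr{2^iy+t}+\fr{2^iy-t}$ is less than $1$, so it equals $\fr{2^{i+1}y}$.
Hence $k\mu(y)=1$, that is, $y\in\cO$. After a cyclic change of the index, we
may assume that $y=1/A$. The summands with $i=0$ and $i=k-1$ give
\[
 \fr{1/A+t}\le2/A,\qquad \fr{2^{k-1}/A+t}\le1/A.
\]
It follows that $\|(2^{k-1}-1)/A\|\le2/A$, which is false for $k\ge3$. Thus
$\Phi(y,t)\ge2$.

For the second inequality, the identity $(p-1)t=p(p^iy+t)-(p^{i+1}y+t)$ gives
\[
 \|(p-1)t\|\le p\fr{p^iy+t}+\fr{p^{i+1}y+t}.
\]
Summing over $0\le i<k$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:niho}]
Let $d$ be given by \eqref{eq:crt}. We have $n/k=rm$ and $r>c$. By
Theorem~\ref{thm:criterion}, it is enough to prove that
\begin{equation}\label{eq:goal}
 n\lambda_d(x)\ge\kappa rm+r
 \qquad\text{for all }x\in\T[p^n-1]\setminus\T[A].
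\end{equation}
This is clear if $\lambda_d(x)>3/k$. We may therefore assume that
$\nu(x)+\nu(dx)\le3/k$. Write $x=x_1+x_2+x_3$ with $x_i\in\T[M_i]$.

We first show that $x_3=0$. Put
\[
 z=(p^h-1)(p^m-1)x=(p^h-1)(p^m-1)x_3\in\T[M_3].
\]
Two applications of \eqref{eq:difference} give
$\nu(z)+\nu(d_3z)\le12/k\le\delta$. By \eqref{eq:d3}, $z=0$. Since
$(p^h-1)(p^m-1)$ is coprime to $M_3$, we get $x_3=0$.

Next we show that $x_1\in\T[A]$. The element $z'=(p^m-1)x=(p^m-1)x_1$ lies in
$\T[M_1]$ and satisfies $\nu(z')+\nu(d_1z')\le6/k\le\varepsilon$. Since $d_1$
is separating, $Az'=0$. As $M_2$ is coprime to $M_1$, this means that $Ax_1$
is killed by $p-1$. It is also killed by $M_1/A$, and
$M_1/A\equiv r\equiv1\pmod{p-1}$. Hence $Ax_1=0$.

Since $x\notin\T[A]$, it follows that $x_2\ne0$, and so $p^jx_2\notin\T[A]$
for all $j$. We have $-dx=ex_1-x_2$. The sequences $(p^ix_1)$ and $(p^ix_2)$
are periodic with the coprime periods $k$ and $m$. The Chinese remainder
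theorem therefore gives
\[
 n\lambda_d(x)=r\sum_{j=0}^{m-1}\Phi(x_1,p^jx_2).
\]
By Lemma~\ref{lem:mixed}, every term of this sum is at least $\kappa$. Since
$(p-1)x_2\ne0$, Lemma~\ref{lem:escape} provides an index $j$ with
$\|(p-1)p^jx_2\|>1/(2p)$. By Lemma~\ref{lem:mixed} again, the corresponding
term exceeds $k/(2p(p+1))\ge\kappa+1$. This proves \eqref{eq:goal}.
\end{proof}

\section{Concluding remarks}

Helleseth's vanishing conjecture fails in every characteristic and in almost
every degree. The counterexamples have two ingredients: a subfield on which
the decimation gives low $p$-divisibility, and an extension on which it is
otherwise generic.

The proof counts counterexamples in explicit congruence classes, but it does
not give one in closed form. The degrees it reaches are far beyond the range
of the computer searches, and the least degree of a counterexample is unknown.
The method needs a proper subfield other than $\gf_p$, so it leaves the
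conjecture open for prime $n$. It also leaves open the case $d=s(p^m-1)+1$
with $n/m$ small and greater than two.

\appendix

\section{The Gauss periods}\label{app:period}

We prove Lemma~\ref{lem:period}. The nonvanishing is a special case of a
classical criterion for periods of composite modulus; see Evans~\cite{E81}. We
give a direct argument.

\begin{proof}
Let $N$ be the order of $\zeta$, so that $N$ divides $A$. For each prime power
$\ell^b$ exactly dividing $N$, choose a character $\rho_\ell$ of
$(\Z/\ell^b\Z)^*$ as follows. If $b=1$, take the trivial character. If
$b\ge2$, take a primitive character whose order is a power of $\ell$. For odd
$\ell$, any character of order $\ell^{b-1}$ will do; for $\ell=2$, any
primitive character will do. Let $\rho$ be the product of these characters,
viewed on $(\Z/N\Z)^*$, and put
\[
 g=\sum_{t\in(\Z/N\Z)^*}\rho(t)\zeta^t.
\]
By the Chinese remainder theorem, $g$ is a product of Gauss sums of the
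$\rho_\ell$, each formed with a primitive $\ell^b$th root of unity. Such a
factor equals $-1$ if $b=1$, and has absolute value $\ell^{b/2}$ if $b\ge2$.
Hence $g\ne0$. (For $N=1$, we have $g=1$.)

Every prime factor of the order of $\rho$ divides $A$, so this order is
coprime to $k$ by Lemma~\ref{lem:gcd}. Since $p^k\equiv1\pmod N$, it follows
that $\rho(p)=1$. Therefore
\[
 \sum_{t\in(\Z/N\Z)^*}\rho(t)\,\eta(\zeta^t)=kg\ne0.
\]
The numbers $\eta(\zeta^t)$ are Galois conjugates of $\eta(\zeta)$, so
$\eta(\zeta)\ne0$.

The algebraic integer $\eta(\zeta)$ lies in the subfield of the $A$th
cyclotomic field fixed by the automorphism that raises $A$th roots of unity to
the $p$th power. This subfield has degree $\varphi(A)/k$. All conjugates of
$\eta(\zeta)$ have absolute value at most $k$. Its norm from this subfield is
thus a nonzero integer $R$ with $|R|\le k^{A/k}$. Since $R/\eta(\zeta)$ is an
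algebraic integer,
\[
 0\le v(\eta(\zeta))\le v_p(R)\le\log_p|R|\le c.\qedhere
\]
\end{proof}

\section{The binary example}\label{app:example}

We prove Theorem~\ref{thm:example} by repeating the count of
Section~\ref{sec:count} with ordinary binary digits.

\begin{proof}
Take $p=2$, $k=19$, $A=524287$, and $n=19r$, where $r=1000003$ is prime. The
set of decimations in the theorem is $\cD_n$. We have
\[
 c=\frac A{19}\log_219<118000<r,\qquad \frac{2r+c}n<0.112.
\]
Call $d\in\cD_n$ \emph{exceptional} if $\lambda_d(x)\le0.112$ for some
$x\in\T[q-1]\setminus\T[A]$. By Theorem~\ref{thm:criterion}, it is enough to
show that fewer than $10\%$ of the elements of $\cD_n$ are exceptional.

Put $M=(q-1)/A$. Since $M\equiv r\pmod A$, we have $\gcd(A,M)=1$. Modulo any
prime factor $\ell$ of $M$, the element $2^{19}$ therefore has order $r$, so
$\ell\equiv1\pmod{2r}$. There are fewer than $n$ such primes. Hence every
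divisor $N>1$ of $M$ satisfies
\begin{equation}\label{eq:exampleN}
 N>2^{20},\qquad
 \frac{\varphi(N)}N\ge1-\sum_{i=1}^n\frac1{2ri}>0.99.
\end{equation}

For $L\ge21$, let $\cS_L$ be the set of pairs $(x,y)\in\T[q-1]^2$ such that
$\mu(x)+\mu(y)\le0.112$ and the elements $Ax$ and $Ay$ have the same order
$N$, with $2^{L-1}<N\le2^L$. For such a pair, $\fr x$ and $\fr y$ are
multiples of $1/(AN)$. Two distinct first coordinates, belonging to the orders
$N$ and $N'$, differ by at least $1/(ANN')>2^{-19-2L}$. Thus the first $19+2L$
binary digits of $\fr x$ determine $x$, and hence $N$. The first $19+L$ digits
of $\fr y$ then determine $y$.

The set $\cS_L$ is invariant under $(x,y)\mapsto(2x,2y)$ and under
$(x,y)\mapsto(y,x)$. By \eqref{eq:wt}, $\mu(x)$ is the density of ones among
the digits of $\fr x$. For a uniformly chosen pair in a nonempty $\cS_L$, each
digit of either coordinate is therefore equal to $1$ with probability at most
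$0.056$. The entropy of such a digit, in bits, is at most
\[
 -0.056\log_20.056-0.944\log_20.944=0.3113\ldots<\frac5{16}.
\]
By \eqref{eq:subadditive},
\[
 |\cS_L|\le2^{5(38+3L)/16}.
\]

If $d$ is exceptional, then $(x,-dx)\in\cS_L$ for some $x\notin\T[A]$ and some
$L\ge21$. The length of the orbit of $x$ under doubling divides $19r$ but not
$19$, so it is at least $r$. Hence $-dx=y$ holds for at least $r$ pairs
$(x,y)\in\cS_L$. On the other hand, for a fixed pair this equation determines
$d$ modulo $N$. As $\gcd(A,N)=1$, it holds for a proportion at most
$1/\varphi(N)$ of $\cD_n$. By \eqref{eq:exampleN}, the proportion of
exceptional $d$ is at most
\[
 \frac1r\sum_{L\ge21}\frac{2^{5(38+3L)/16}}{0.99\cdot2^{L-1}}
 =\frac{2^{185/16}}{0.99\,r\,(1-2^{-1/16})}<0.08.\qedhere
\]
\end{proof}

\end{document}
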